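\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Nm}{\mathbf{N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}
\newtheorem*{mainthm}{Main Theorem}
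\numberwithin{equation}{section}

\title{Primes of Given Trace in a Cubic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Behnke, Ash--Friedberg and Mao count the totally positive integers of given trace in a totally real field. We count the primes among them when the field is cubic. Every large integer $a$ satisfying the necessary congruence conditions is shown to be the trace of $\asymp a^2/\log a$ totally positive primes. This is an analogue of Vinogradov's three primes theorem. The proof applies to cubic norm forms on affine planes that miss the origin, and shows for instance that $x^3+2y^3-6xy+4$ is prime infinitely often.
\end{abstract}

\maketitle

\section{Introduction}

Hecke's work \cite{hecke} on the fractional parts of multiples of a quadratic irrational amounts to counting the totally positive integers of given trace in a real quadratic field. Behnke \cite{behnke} and Ash--Friedberg \cite{af} take up this problem in higher degree. In a totally real cubic field $K$ of discriminant $D$, with $\Tr(O_K)=\kappa\ZZ$, the totally positive integers of trace $a\in\kappa\ZZ$ are the lattice points of a triangle of area
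\[
r_a=\frac{\kappa a^2}{2\sqrt D}.
\]
Mao \cite{mao} finds an asymptotic formula for a weighted average of the error made in approximating their number by $r_a$.

We ask whether the triangle contains a prime. Let $P_a$ be the number of totally positive integers of trace $a$ whose norm is a prime number. Call $a$ \emph{admissible} if for every prime $p$ some integer of trace $a$ has norm prime to $p$. One expects $P_a\sim\fS(a)r_a/(3\log a)$, where $\fS(a)$ is a product of local densities. If $O_K$ is replaced by the split ring $\ZZ^3$, the corresponding question is whether $a=p_1+p_2+p_3$, and Vinogradov's answer depends on the three summands being independent. In a field we must instead find a prime among about $a^2$ values, each of size about $a^3$, of a cubic polynomial in two variables.

This is the density of the sequence $x^3+2y^3$, in which Heath-Brown \cite{hb} found primes. His sequence consists of the norms of the integers in a plane through the origin. A factorization of such an integer gives an equation $\alpha\cdot\beta=0$ in vectors $\alpha,\beta\in\ZZ^3$. After Cauchy's inequality one has $\alpha\cdot\beta_1=\alpha\cdot\beta_2=0$, and the argument rests on the fact that $\alpha$ is then proportional to $\beta_1\times\beta_2$. Our equations are $\alpha\cdot\beta_1=\alpha\cdot\beta_2=a$ with $a\ne0$. Whether they have a short solution is governed by a Kloosterman fraction whose denominator varies with both $\beta_1$ and $\beta_2$.

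We deal with this by sorting the pairs $(\beta_1,\beta_2)$ into lattice planes $w\cdot\beta=q$, where $w$ is a short vector orthogonal to $\beta_2-\beta_1$. Inside one plane the equations become a congruence, to the fixed modulus $q$, for a $2\times2$ determinant. As $w$ varies the planes correspond to boxes in $(\ZZ/q\ZZ)^2$ that hardly overlap, so we may average over all boxes. That average can be estimated with Parseval's identity, the large sieve and Weil's bound. We obtain a bilinear estimate for factors whose norm lies between the powers $1/3$ and $4/9$ of the whole, which is enough for Harman's sieve \cite{harman}.

\begin{mainthm}
Let $K$ be a totally real cubic field. For every sufficiently large admissible $a$ we have $\fS(a)\asymp1$ and
\[
\frac13\,\fS(a)\,\frac{r_a}{3\log a}\le P_a\ll\frac{a^2}{\log a}.
\]
In particular, $a$ is the trace of a totally positive prime of $O_K$.
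\end{mainthm}

The product $\fS(a)$ is defined in \eqref{sing}. The proof works for any cubic field and any rational plane that misses the origin, and the plane may also be held fixed. This gives the following case of the conjecture of Bunyakovsky in two variables.

\begin{thm}\label{poly}
Let $f\in\ZZ[x,y]$ be a cubic polynomial which is irreducible over $\QQ$ and has no fixed prime divisor. Suppose that the complex projective curve $f=0$ consists of three lines with no common point. Then $f(x,y)$ is prime for $\asymp X^2/\log X$ of the integer points with $|x|,|y|\le X$.
\end{thm}

Three lines through one point of the affine plane give a binary cubic form, possibly translated. This is the setting of Heath-Brown and Moroz \cite{hbm1,hbm2}. Maynard \cite{maynard} treats norm forms on linear subspaces in higher degree, and Li \cite{li} treats $x^3+2y^3$ with $y$ small. All of these works use homogeneity, and to our knowledge Theorem \ref{poly} was not known for any $f$. Among norms from $\QQ(i)$, Merikoski \cite{mer} has extended the theorem of Friedlander and Iwaniec \cite{fi} to the inhomogeneous polynomial $x^2+(y^2+1)^2$. For a quadratic field our problem concerns a quadratic polynomial in one variable, where only results on average are known; see \cite{gmpp}. Bilinear forms with Kloosterman fractions in scalar variables are estimated in \cite{dfi,pascadi}, but we do not use those bounds. The device of subtracting a sieve model from one factor of a bilinear sum is taken from \cite{hb,maynard}.

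Section 2 sets up the sequence to be sifted and finds its level of distribution. Section 3 contains the estimate for determinants modulo $q$, and Section 4 applies it to the equation $\alpha\cdot\beta=a$. In Section 5 we carry out the sieve and deduce both theorems. Section 6 gives two examples.

We write $e(t)=e^{2\pi it}$, and $\tau$ is the divisor function. The \emph{content} of an integer vector is the greatest common divisor of its entries, and a vector of content $1$ is \emph{primitive}. The length of a shortest nonzero vector of a lattice $\Gamma$ is $\lambda(\Gamma)$. An integer is \emph{$z$-rough} if it has no prime factor less than $z$, and an ideal is $z$-rough if its norm is.

\section{Sequences Constructed from a Cubic Field}

Let $K$ be any cubic field, and let $K_\RR=K\otimes\RR$. Fix a fractional ideal $\fc$ and a subgroup $\Lambda\subset\fc$ of rank two. Let $\ell:\fc\to\ZZ$ be a surjective linear form vanishing on $\Lambda$. We consider a coset
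\[
\cP=\xi+\Lambda\subset\fc,\qquad a=\ell(\xi)\ne0,
\]
and put $f(\nu)=\Nm(\nu\fc^{-1})$ for $\nu\in\cP$. Let $g(p)$ be the proportion of the classes in $\cP/p\Lambda$ on which $p\mid f(\nu)$. We assume that $g(p)<1$ for all $p$, and define
\begin{equation}\label{sing}
V(z)=\prod_{p<z}(1-g(p)),\qquad \fS=\prod_p\frac{1-g(p)}{1-1/p}.
\end{equation}
The product $\fS(a)$ of the Main Theorem is the one attached to the coset of integers of trace $a$.

Fix a smooth function $F\ge0$ with compact support in $K_\RR^\times$. Let $X$ be large, and put $Z=X^3$, so that $f(\nu)\asymp Z$ when $F(\nu/X)\neq0$. Let $I$ be the integral of $F(\nu/X)$ over the real plane $\xi+\RR\Lambda$, with the measure for which $\Lambda$ has covolume one. We assume that $I\ge c_0X^2$ for a fixed $c_0>0$. This forces $a\ll X$. Implied constants may depend on $K,\fc,\Lambda,F,c_0$, but \emph{all estimates are uniform in $\xi$}.

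If $\Gamma\subset\Lambda$ has finite index, then on any coset of $\Gamma$ in $\cP$ we have
\begin{equation}\label{count}
\sum_\nu F(\nu/X)=\frac{I}{[\Lambda:\Gamma]}+O\Big(1+\frac{X}{\lambda(\Gamma)}\Big).
\end{equation}
This is a Riemann sum estimate if the second minimum of $\Gamma$ is at most $X$. Otherwise the sum and the main term are both absorbed by the error term.

Write $\ell(\nu)=\Tr(\delta_0\nu)$. If $\mathfrak D$ is the different, then $\mathfrak e=\delta_0\fc\mathfrak D$ is an integral ideal. Put $M_0=6\,[\ker\ell:\Lambda]\Nm\mathfrak e$. For an integral ideal $\fa$, let $t(\fa)$ be the largest rational integer dividing it, and let $\Lambda_\fa=\Lambda\cap\fa\fc$ and $\cP_\fa=\cP\cap\fa\fc$.

\begin{lemma}\label{index}
Suppose that $(\Nm\fa,M_0)=1$. Then $[\Lambda:\Lambda_\fa]=\Nm\fa/t(\fa)$. The set $\cP_\fa$ is a coset of $\Lambda_\fa$ if $t(\fa)\mid a$, and is empty otherwise. Moreover, the sum of $1/\lambda(\Lambda_\fa)$ over any set of $T$ ideals is $\ll T^{1/2+o(1)}$.
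\end{lemma}

\begin{proof}
The group $\ell(\fa\fc)$ contains $\Nm\fa$. For $t\mid\Nm\fa$, it lies in $t\ZZ$ if and only if $t\mid\mathfrak e\fa$, that is, $t\mid\fa$. Hence $\Lambda+\fa\fc=\ker\ell+\fa\fc=\ell^{-1}(t(\fa)\ZZ)$, which gives the first two claims. There are $O(U^2)$ nonzero elements of $\Lambda$ of length at most $U$, and each lies in $\ll U^{o(1)}$ of the lattices $\Lambda_\fa$ by the divisor bound. The last claim follows by partial summation.
\end{proof}

Let $\rho(p)$ be the number of ideals of norm $p$. For $p\nmid M_0$ the lemma gives $g(p)\le3/p$ and $g(p)=\rho(p)/p+O(p^{-2})$, and always $g(p)\le1-p^{-2}$. Let $\rho_K$ be the residue of $\zeta_K$ at $1$, let $\varphi_K(r)=\#(O_K/rO_K)^\times$, and let $V_K(z)=\prod_{p<z}\varphi_K(p)/p^3$. By the prime ideal theorem, uniformly in $\xi$,
\begin{equation}\label{mertens}
\fS\asymp1,\qquad V(z)\sim\fS\prod_{p<z}\Big(1-\frac1p\Big)\sim\fS\rho_KV_K(z).
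\end{equation}

We use the fundamental lemma of the sieve \cite[Lemma 6.8]{opera} in the following form. In a sieve problem of bounded dimension, sifting by the primes $p<z$ gives the expected main term times $1+O(e^{-s})$, with an error at most the sum of the absolute values of the remainders for squarefree moduli $h\le z^s$ composed of these primes. In our applications any $s\ge30$ is allowed. Let $S(\fa,z)$ be the sum of $F(\nu/X)$ over the $\nu\in\cP_\fa$ for which $f(\nu)$ is $z$-rough.

\begin{prop}\label{typeI}
Fix $0<\epsilon,\delta<1/2$. There is $c>0$ such that the following hold for large $X$.
\begin{enumerate}
\item[(a)] If $2\le z\le Z^\delta$, $s\ge30$ and $z^s\le Z^{\epsilon/10}$, then
\[
\sum_{\substack{\Nm\fa\le Z^{2/3-\epsilon}\\ \fa\ Z^\delta\text{-rough}}}\Big|S(\fa,z)-\frac{IV(z)}{\Nm\fa}\Big|\ll\frac{e^{-s}X^2}{\delta\log z}+X^{2-c},
\]
with an implied constant independent of $\delta$.
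\item[(b)] The $\nu$ with $p^2\mid f(\nu)$ for some $p\ge Z^\delta$ contribute $O(X^{2-c})$ to $\sum_{\nu\in\cP}F(\nu/X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $t(\fa)=1$. The condition $h\mid f(\nu)$ selects $h^2\prod_{p\mid h}g(p)$ cosets of $h\Lambda_\fa$ in $\cP_\fa$. By \eqref{count} and the fundamental lemma,
\[
S(\fa,z)=\frac{IV(z)}{\Nm\fa}\big(1+O(e^{-s})\big)+O\big(z^{3s}(1+X/\lambda(\Lambda_\fa))\big).
\]
We have $\sum1/\Nm\fa\ll1/\delta$. By Lemma \ref{index} the last terms add up to $\ll Z^{2/3-\epsilon/5+o(1)}$. If $t(\fa)>1$, then $t(\fa)\ge Z^\delta$, and we bound $S(\fa,z)$ by \eqref{count}. The main terms for these ideals add up to $\ll X^2\sum_{t\ge Z^\delta}t^{-2}\log Z$. This proves (a).

In (b), the ideal $\nu\fc^{-1}$ has a factor of norm $p^2$ or $p^3$, and $p\ll X^{3/2}$. By \eqref{count} and Lemma \ref{index} the contribution is $\ll X^2Z^{-\delta}+X^{7/4+o(1)}$.
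\end{proof}

We also quote Mitsui's theorem \cite{mitsui}, which comes from the zero-free region for Gr\"ossencharacter $L$-functions. In the form below it follows from the main theorem of Kai \cite{kai} and Siegel's bound for the exceptional zero.

\begin{prop}\label{mitsui}
Fix a fractional ideal $\fr$ and $C>0$. Let $\mathcal C\subset K_\RR$ be a convex open set inside the ball of radius $T\geq3$ about $0$. Let $1\le r\le(\log T)^C$ be an integer, and let $\beta_0\in\fr$ with $\beta_0\fr^{-1}$ prime to $r$. Then
\[
\sum_{\substack{\pi\in\mathcal C\cap(\beta_0+r\fr)\\ \pi\fr^{-1}\text{ prime}}}\log\Nm(\pi\fr^{-1})=\frac{\vol\mathcal C}{\rho_K\varphi_K(r)\covol\fr}+O\big(T^3(\log T)^{-C}\big).
\]
\end{prop}

\section{Bilinear Forms in a Determinant}

Let $Q$ be a positive integer, let $R\ge\max(2,Q^{1/2})$, and let $\psi$ be any complex function on $\ZZ/Q\ZZ$. Norms are taken with respect to counting measure, and $\hat\psi(\mu)=\sum_{D\bmod Q}\psi(D)e(-\mu D/Q)$. In this section $U\prec V$ means $U\ll R^{o(1)}V$. We often use the bound $\sum_{1\le r\le T}(r,Q)\le T\tau(Q)$.

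For $z_0\in\ZZ^2$ define
\[
\cL(z_0)=\sup_{|c_1|,|c_2|\le1}\Big|\sum_{z_1,z_2\in z_0+[-R,R]^2}c_1(z_1)c_2(z_2)\,\psi(\det(z_1,z_2))\Big|,
\]
where $z_1,z_2$ are integer points. This depends only on $z_0$ modulo $Q$, and $\EE$ denotes the average over $z_0\in(\ZZ/Q\ZZ)^2$.

\begin{prop}\label{det}
We have $\EE\cL\prec R^{7/2}Q^{-1/2}\|\psi\|_2+R^4Q^{-1}\|\hat\psi\|_\infty$.
\end{prop}

\begin{proof}
Apply Cauchy's inequality in $z_2$, majorize the box for $z_2$ by a smooth function, and open the square. Call the two copies of $z_1$ by the names $z$ and $z+m$, and write $z_2=z+p$. Fixing one of the $O(R^2)$ values of $z-z_0$, we find that
\[
\EE\cL^2\ll R^4Q^{-2}\sum_{z\bmod Q}\sum_{|m|\le3R}|S(z,m)|,
\]
where
\[
S(z,m)=\sum_{p\in\ZZ^2}\Phi(p/R)\,\psi(\det(z,p))\,\overline{\psi(\det(z+m,z+p))}
\]
and $\Phi$ is a bounded translate of a fixed smooth function of compact support. So it suffices to prove that
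\begin{equation}\label{goal}
\sum_{z,m}|S(z,m)|\prec QR^3\|\psi\|_2^2+R^4\|\hat\psi\|_\infty^2.
\end{equation}
The nonempty fibers of $z\mapsto\det(z,p)$ have size $Q\cdot(p,Q)$, where $(p,Q)$ is the greatest common divisor of $Q$ and the entries of $p$. Hence $m=0$ contributes $\prec QR^2\|\psi\|_2^2$.

Now let $m=km_0$ with $m_0$ primitive and $k\geq 1$. We may restrict to a dyadic range $M\le|m_0|<2M$, $k\le3R/M$. Choose $m_1\in\ZZ^2$ with $\det(m_0,m_1)=1$, and write
\[
z=um_0+vm_1,\qquad p=rm_0+sm_1.
\]
Then $u,v$ run modulo $Q$, and
\[
S(z,m)=\sum_{r,s}\Phi(p/R)\,\psi(us-vr)\,\overline{\psi(us-vr+k(v+s))}.
\]

In the terms with $s=0$ we have $r\ll R/M$, and
\[
\sum_v|\psi(-vr)\psi(v(k-r))|\le(r,Q)^{1/2}(k-r,Q)^{1/2}\|\psi\|_2^2.
\]
Since $r$ and $k-r$ are not both zero, the sum over $r,k$ is $\prec(Q^{1/2}+R/M)(R/M)\|\psi\|_2^2$. Summing over $u$ and $m_0$ gives $\prec QR^3\|\psi\|_2^2$.

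For $s\ne0$ we expand
\[
\psi(D)\overline{\psi(D+t)}=\sum_{\kappa\bmod Q}\Psi(\kappa,t)\,e(\kappa D/Q).
\]
The coefficients satisfy
\begin{align}
\Psi(\kappa,t)&=Q^{-2}\sum_{\mu\bmod Q}\hat\psi(\mu+\kappa)\overline{\hat\psi(\mu)}\,e(-\mu t/Q),\label{psi1}\\
\sum_{\kappa,t\bmod Q}|\Psi(\kappa,t)|^2&=Q^{-1}\|\psi\|_2^4.\label{psi2}
\end{align}
Write $m_1=\theta m_0+m_0'/|m_0|^2$, where $m_0'$ is $m_0$ rotated through a right angle and $\theta=\theta(m_0)$ is real. Then $p=(r+\theta s)m_0+sm_0'/|m_0|^2$. Poisson summation in $r$ turns the terms with $s\neq0$ into
\begin{equation}\label{poisson}
\frac RM\sum_{s\ne0}\sum_{\kappa\bmod Q}\ \sum_{j\equiv\kappa v\,(Q)}G\Big(\frac{jR}{QM},\frac{s}{RM}\Big)\Psi(\kappa,k(v+s))\,e\Big(\frac{\kappa us+js\theta}{Q}\Big),
\end{equation}
where
\[
G(x,y)=\int_\RR\Phi\Big(\frac{tm_0}{M}+\frac{yMm_0'}{|m_0|^2}\Big)e(-tx)\,dt.
\]
As $m_0$ varies, $G$ stays in a bounded subset of the Schwartz space, and it vanishes unless $y\ll1$.

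Consider the terms with $j=0$. There are $(v,Q)$ values of $\kappa$. Insert \eqref{psi1}, and note that $\sum_{s\ne0}G(0,s/RM)e(sx)\ll\min(RM,\|x\|^{-1})$, where $\|x\|$ is the distance from $x$ to $\ZZ$. With $x=(\kappa u-\mu k)/Q$, the sum of this bound over $\mu$ is $\prec(k,Q)RM+Q$. These terms are therefore
\[
\prec(v,Q)\,Q^{-2}\|\hat\psi\|_\infty^2\big((k,Q)R^2+QR/M\big),
\]
and their sum over $u,v,k,m_0$ is $\prec R^4\|\hat\psi\|_\infty^2$.

It remains to treat $j\neq0$. With negligible error we restrict to $0<|j|\prec QM/R$ and $0<|s|\ll RM$. We then remove $G$ by Fourier inversion, using $\hat G(\zeta)\ll(1+|\zeta|)^{-3}$ uniformly in $m_0$. So we may replace \eqref{poisson} by $(R/M)U$, where
\[
U=\sum_{j,s}\ \sum_{\kappa:\ \kappa v\equiv j\,(Q)}c_{j,s}\Psi(\kappa,k(v+s))\,e\Big(\frac{\kappa us+js\theta}{Q}\Big)
\]
and the $c_{j,s}$ have modulus one and are independent of $u$ and $m_0$.

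Fix $v$ and $k$. If $\kappa s\equiv b$ modulo $Q$, then $js\equiv bv$ modulo $Q$. Thus $b$ and $n=\lfloor js/Q\rfloor$ determine $js$, and orthogonality in $u$ gives
\[
\sum_u|U|^2=Q\sum_{b\bmod Q}\Big|\sum_{|n|\prec M^2}C_{b,n}\,e(n\theta)\Big|^2.
\]
Here $C_{b,n}$ is the sum of $c_{j,s}\Psi(\kappa,k(v+s))$ over the triples $(j,s,\kappa)$ belonging to $b$ and $n$. As $js\neq0$, there are $\prec(v,Q)$ such triples by the divisor bound.

The points $\theta(m_0)$ are well spaced. Indeed, if $m_0=(x,y)$ with $|y|\ge|x|$ and $m_1=(x_1,y_1)$, then $\theta=y_1/y+O(M^{-2})$ and $xy_1\equiv1\pmod y$. The case $|x|>|y|$ is symmetric. By the spacing of Farey fractions, an interval of length $M^{-2}$ modulo one contains $\theta(m_0)$ for $O(1)$ vectors $m_0$. We apply the large sieve \cite[Theorem 7.7]{ik}. Since each $\kappa$ occurs with $\prec1$ values of $j$, we get
\begin{equation}\label{ls}
\sum_{u,m_0}|U|^2\prec QM^2\,(v,Q)\sum_s\sum_\kappa|\Psi(\kappa,k(v+s))|^2.
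\end{equation}

We claim that for every $t$ modulo $Q$,
\begin{equation}\label{mult}
\sum_{k,s,v:\ k(v+s)\equiv t\,(Q)}(v,Q)\prec R^2.
\end{equation}
Fix $h\mid Q$ and consider the $v$ with $(v,Q)=h$. Fix also $h'=(k,Q/h)$. The congruence requires $ks\equiv t\pmod{hh'}$, and then has at most $h'$ solutions $v$. Since $0<|ks|\ll R^2$ and $hh'\le Q\le R^2$, there are $\prec R^2/(hh')$ pairs $(k,s)$. This proves \eqref{mult}.

By \eqref{ls}, \eqref{mult} and \eqref{psi2}, the sum of $|(R/M)U|^2$ over $u,v,k,m_0$ is $\prec R^4\|\psi\|_2^4$. There are $O(Q^2R^2)$ terms, so Cauchy's inequality completes the proof of \eqref{goal}.
\end{proof}

Define $\cL_k$ in the same way as $\cL$, with the extra condition that $z_2-z_1$ is nonzero and has content $k$.

\begin{cor}\label{detk}
For all $k\ge1$ and $E\ge1$,
\[
\EE\cL_k\prec E\big(R^{7/2}Q^{-1/2}\|\psi\|_2+R^4Q^{-1}\|\hat\psi\|_\infty\big)+E^{-1}R^4Q^{-1}\|\psi\|_1.
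\]
\end{cor}

\begin{proof}
For $z_1\ne z_2$, detect the condition by the M\"obius sum $\sum_{kh\mid z_2-z_1}\mu(h)$. For $h\le E$, express $z_1\equiv z_2\pmod{kh}$ by additive characters. This bounds the term by $\cL+O(R^2|\psi(0)|)$, and $|\psi(0)|\le\|\psi\|_2$. For $h>E$ write $z_2-z_1=hp$ with $0<|p|\le3R/h$. The average of $|\psi(\det(z_1,hp))|$ over $z_1$ is at most $(h,Q)(p,Q)\|\psi\|_1/Q$. Now sum over $p$, and use $\sum_{h>E}(h,Q)h^{-2}\prec1/E$.
\end{proof}

\section{Working with the Inner Product}

The next theorem is the main step of the paper. It does not involve the field. In this section $U\prec V$ means $U\ll B^{o(1)}V$.

\begin{thm}\label{bilinear}
Given $\epsilon,C>0$ there is $C'>0$ with the following property. Let $B\ge3$ and $B^{5/4+\epsilon}\le A\le B^{2-\epsilon}$, and let $a$ be an integer with $0<|a|\le AB$. Let $d:\ZZ^3\to[-1,1]$ be supported on primitive vectors of length at most $B$. Suppose that
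\begin{equation}\label{sw}
\Big|\sum_{\beta\in\cQ,\ \beta\equiv\beta_0\,(r)}d(\beta)\Big|\le B^3(\log B)^{-C'}
\end{equation}
for all boxes $\cQ$ with sides parallel to the axes, all $\beta_0$, and all $r\le(\log B)^{C'}$. Then
\[
\sum_{\alpha\in\ZZ^3,\ |\alpha|\le A}\Big|\sum_{\beta:\ \alpha\cdot\beta=a}d(\beta)\Big|^2\ll_{\epsilon,C}AB^4(\log B)^{-C}.
\]
\end{thm}

We may assume that $B$ is large. For $0\neq v\in\ZZ^3$ let $v^\perp$ be the lattice of integer vectors orthogonal to $v$. We use three elementary facts.
\begin{enumerate}
\item[(G1)] If $v$ is primitive, then $v^\perp$ has covolume $|v|$, and for $U\ge|v|$ it has $\ll U^2/|v|$ points of length at most $U$.
\item[(G2)] Hence for $T\le U$ there are $\ll U^2T^2$ vectors $v$ with $|v|\le U$ and $\lambda(v^\perp)\le T$.
\item[(G3)] A convex set of area $S$, symmetric about $0$, contains $\ll1+S/\Delta$ primitive vectors of a plane lattice of covolume $\Delta$.
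\end{enumerate}

Fix a smooth $\Omega:\RR^3\to[0,1]$ equal to $1$ on the unit ball and supported in the ball of radius $2$. The sum in the theorem is at most $\sum d(\beta_1)d(\beta_2)N(\beta_1,\beta_2)$, where
\[
N(\beta_1,\beta_2)=\sum_{\alpha\cdot\beta_1=\alpha\cdot\beta_2=a}\Omega(\alpha/A).
\]
Pairs with $\beta_2=-\beta_1$ contribute nothing. If $\beta_2=\beta_1$, then one of the three products in $\alpha\cdot\beta_1=a$ is nonzero. Fixing the factors of the other two and using the divisor bound, we see that these pairs contribute $\prec(AB)^2\le AB^{4-\epsilon}$.

From now on $\beta_1$ and $\beta_2$ are linearly independent and of length at most $B$. Write
\[
m=\beta_2-\beta_1=km_0,\qquad n=\beta_1\times\beta_2,\qquad \beta_1\times m_0=gn_0,
\]
with $m_0,n_0$ primitive and $k,g\ge1$. Thus $n=kgn_0$. The real solutions $\alpha$ form the line $\alpha^*+\RR n$, where $\alpha^*=a\,(m\times n)/|n|^2$. The values of $\alpha\cdot\beta_1$ on $m^\perp$ are the multiples of $g$. So the line has integer points if and only if $g\mid a$, and then their spacing is $|n_0|$. The expected value of $N$ is therefore
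\[
M=\fs J,\qquad \fs=kg\,1_{g\mid a},\qquad J=\int_\RR\Omega\Big(\frac{\alpha^*+tn}{A}\Big)dt\ll\frac A{|n|}.
\]
We first record some upper bounds.

\begin{lemma}\label{trivial}
Fix $m$ with $0<|m|\le2B$, and let $B^{-1/4}\le\delta\le1$. Summing over $\beta_1$ with $0<|n|\le\delta B|m|$, we have
\[
\sum N\prec\frac{\delta AB^2}{|m_0|},\qquad \sum\frac{\fs}{|n|}\ll\frac{\delta B^2\log B}{|m_0|}.
\]
Furthermore, the sum of $k\cdot(g,a)$ over all pairs $(\beta_1,\beta_2)$ with $kg>B^{1/2}$ is $\prec B^{11/2}$.
\end{lemma}

\begin{proof}
The vector $\beta_1\times m_0\in m^\perp$ determines $\beta_1$ modulo $\ZZ m_0$, hence up to $O(B/|m_0|)$ choices. Let $w_1,w_2$ be a reduced basis of $m^\perp$, so $|w_1||w_2|\asymp|m_0|$, and put $q_i=w_i\cdot\beta_1$. Then $\beta_1\times m_0=\pm(q_2w_1-q_1w_2)$, and so $q_i\ll\delta B|w_i|$. A solution $\alpha$ is $x_1w_1+x_2w_2$ with $x_i\ll A/|w_i|$ and $x_1q_1+x_2q_2=a$. There are $\prec\delta AB$ quadruples with both products nonzero, and $\prec B^2\le\delta AB$ with one product zero. This gives the first bound.

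Next, $\fs/|n|=1_{g\mid a}/|n_0|$ and $|n_0|\le\delta B|m_0|/g$. By (G3) the sum of $1/|n_0|$ for fixed $g$ is $\ll1+\delta B/g$. Summing over $g\mid a$ gives the second bound.

Finally, (G3) shows that each $g\le B|m_0|$ arises from $\ll B/|m_0|+B^3/g^2$ vectors $\beta_1$. So for fixed $m$ the sum of $k\cdot(g,a)$ with $g>B^{1/2}/k$ is $\prec kB^2+k^2B^{5/2}$. There are $\ll(B/k)^3$ vectors $m$ of content $k$, and the last bound follows.
\end{proof}

To sum the first two bounds over $m$ we use
\begin{equation}\label{summ}
\sum_{|m|\le2B,\ |m_0|\le T}\frac1{|m_0|}\le\sum_{|m_0|\le T}\frac{2B}{|m_0|^2}\ll BT.
\end{equation}
Theorem \ref{bilinear} is a consequence of the following two propositions.

\begin{prop}\label{mainterm}
If $C'$ is large enough, then $\sum d(\beta_1)d(\beta_2)M\ll AB^4(\log B)^{-C}$.
\end{prop}

\begin{proof}
Let $L=(\log B)^{C+1}$. A pair with $|n|\le2B^2/L^2$ has $|m|\le B/L$ or $|n|\le2B|m|/L$. By Lemma \ref{trivial} and \eqref{summ}, the sum of $M$ over such pairs is $\ll AB^4L^{-1}\log B$. In the same way the sum of $\fs$ over all pairs is $\ll B^6\log B$.

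Cut $\RR^3$ into cubes of side $B/L^c$, with $c$ a large absolute constant. We need only keep the pairs of cubes containing a pair with $|n|>2B^2/L^2$. On these $|n|\ge B^2/L^2$. The function $B^2J/A$ and its first derivatives in $\beta_1/B,\beta_2/B$ are then $\ll L^{O(1)}$, because $|a|\le AB$. So $J$ is constant on each pair of cubes up to $O(AB^{-2}L^{-1})$, an acceptable error. It now suffices to show that $\sum d_1(\beta_1)d_2(\beta_2)\fs$ is smaller than $B^6$ by a large power of $\log B$, where $d_1,d_2$ are the restrictions of $d$ to two such cubes.

In terms of Ramanujan sums, $\fs=\sum_{r\mid kg}c_r(ak)$. Each summand is at most $(kg,ak)=k\cdot(g,a)$ in size. So the terms with $r>B^{1/2}$ contribute $\prec B^{11/2}$ by Lemma \ref{trivial}. For the other terms we use
\[
1_{r\mid kg}\,c_r(ak)=\sum_{t_1,t_2\in(\ZZ/r\ZZ)^\times}e\Big(-\frac{a(t_1+t_2)}r\Big)\,1_{t_1\beta_1+t_2\beta_2\equiv0\,(r)}.
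\]
To check this, recall that $\beta_1,\beta_2$ are primitive. Thus $r$ divides $n$ if and only if $\beta_2\equiv l\beta_1\pmod r$ for a unit $l$. In that case the right side is $c_r(a(l-1))$, and $(l-1,r)=(k,r)$.

Put $\hat d_i(x)=\sum_\beta d_i(\beta)e(x\cdot\beta)$ and detect the congruence by additive characters. By Cauchy's inequality the terms with $r\le B^{1/2}$ contribute at most
\[
\sum_{i=1,2}\sum_{r\le B^{1/2}}\frac1r\sum_{h\in(\ZZ/r\ZZ)^3}|\hat d_i(h/r)|^2\ll\log B\sum_{i=1,2}\sum_{r\le B^{1/2}}\frac1r\sum_{(h,r)=1}|\hat d_i(h/r)|^2.
\]
The points $h/r$ on the right are $1/B$-spaced in $(\RR/\ZZ)^3$. So the sum of $|\hat d_i|^2$ over all of them is $\ll B^6$, by the large sieve in three dimensions \cite{huxley}. We use this for $r>(\log B)^{C'/5}$ and \eqref{sw} for smaller $r$. The result is $\ll B^6(\log B)^{1-C'/5}$.
\end{proof}

\begin{prop}\label{errorterm}
There is $\eta=\eta(\epsilon)>0$ such that $\sum d(\beta_1)d(\beta_2)(N-M)\prec AB^{4-\eta}$.
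\end{prop}

\begin{proof}
Let $\eta$ be small in terms of $\epsilon$, and put $W=B^{1/2+3\eta}$. The constants in exponents $O(\eta)$ are absolute.

\emph{Step 1: sorting the pairs into planes.} For a pair $(\beta_1,\beta_2)$, let $\mathcal W$ be the number of primitive $w\in m^\perp$ such that
\begin{equation}\label{wq}
|w|\le W,\qquad q:=w\cdot\beta_1=w\cdot\beta_2\ge WB^{1-2\eta}.
\end{equation}
Fix a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\[
\varpi=\frac{\pi|m_0|}{3W^2}\,\chi\Big(\frac{|m_0|}{B^{1-\eta}}\Big)\mathcal W.
\]
By (G3) we always have $\varpi\ll1$. Call the pair good if
\[
|m_0|\ge2B^{1-\eta},\qquad|n|\ge B^{1-\eta}|m|,\qquad\lambda(m^\perp)\ge B^{1/2-\eta}.
\]
By M\"obius inversion, the disc $|w|\le W$ contains
\[
\frac{6W^2}{\pi|m_0|}+O\Big(\frac{W\log B}{\lambda(m^\perp)}\Big)
\]
primitive vectors of $m^\perp$. For a good pair, the projection of $\beta_1$ to the plane of $m^\perp$ has length $|n|/|m|\ge B^{1-\eta}$. So the condition $|w\cdot\beta_1|<WB^{1-2\eta}$ defines a strip of width at most $2WB^{-\eta}$. By (G3) and the symmetry $w\mapsto-w$, we get $\varpi=1+O(B^{-\eta})$ for good pairs.

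By (G2), the third condition fails for $\ll B^{3-2\eta}$ vectors $m$. Lemma \ref{trivial} and \eqref{summ} show that the sum of $N+M$ is $\prec AB^{4-\eta}$ over the pairs that are not good, and $\prec AB^4$ over all pairs. So we may insert the factor $\varpi$ into our sum, which still runs over all pairs.

Now bring the sum over $w$ outside. We discard the $w$ with $\lambda(w^\perp)<W^{1/2}B^{-2\eta}$. There are $\ll W^3B^{-4\eta}$ of them by (G2). Since \eqref{wq} implies $|w|\ge WB^{-2\eta}$, each is orthogonal to $\ll B^{2+2\eta}/W$ vectors $m$. By Lemma \ref{trivial} each pair $(w,m)$ contributes $\prec AB^2/W^2$, so the loss is $\prec AB^{4-2\eta}$. As $B\le W^2$, we are left to bound
\begin{equation}\label{left}
\sum_{k\le2B^\eta}\ \sum_{WB^{1-2\eta}\le q\le WB}\ \sum_w|T(w,q,k)|,
\end{equation}
where
\[
T(w,q,k)=\sum_{\substack{w\cdot\beta_1=w\cdot\beta_2=q\\ m\text{ of content }k}}d(\beta_1)d(\beta_2)\,\frac{|m|}{kB}\,\chi\Big(\frac{|m|}{kB^{1-\eta}}\Big)(N-M).
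\]
Distinct points of the plane $w\cdot\beta=q$ are automatically linearly independent.

\emph{Step 2: the congruence in one plane.} Choose a reduced basis $e_1,e_2$ of $w^\perp$ with $e_1\times e_2=w$, and $e_3\in\ZZ^3$ with $w\cdot e_3=1$. Then
\begin{equation}\label{basis}
W^{1/2}B^{-2\eta}\le|e_1|,|e_2|\ll W^{1/2}B^{2\eta}.
\end{equation}
In the basis $e_1,e_2,e_3$ the vector $\beta_i$ has coordinates $(z_i,q)$ with $z_i\in\ZZ^2$. Write $z_2-z_1=k(p_1,p_2)$, so that $p_1,p_2$ are coprime, and put $D=\det(z_1,z_2)/k\in\ZZ$. Parametrize the line of real solutions by
\[
\alpha(y)=\frac1q\Big(aw-\frac yk\,\beta_1\times\beta_2\Big),\qquad y\in\RR.
\]
In the dual basis, $\alpha(y)$ has coordinates $(yp_2,\,-yp_1,\,(a-yD)/q)$. It is therefore integral if and only if $y\in\ZZ$ and $yD\equiv a\pmod q$. For a function $\phi$ on $\RR$ define
\[
\Delta_D(\phi)=\sum_{yD\equiv a\,(q)}\phi(y)-1_{(D,q)\mid a}\,\frac{(D,q)}q\int_\RR\phi(y)\,dy.
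\]
Then $N-M$ is the value of $\Delta_D$ at the function $\Omega(\alpha(y)/A)$.

We have $\alpha(y)\times w=-ym_0$. So in $T(w,q,k)$ only the values $|y|\le Y$ occur, where
\[
Y=2AWB^{\eta-1}=AB^{-1/2+O(\eta)}\le q.
\]
Fix a smooth compactly supported $\phi_0$ equal to $1$ on $[-1,1]$, and insert $\phi_0(y/Y)^2$ together with smooth cutoffs in $\beta_1/B$ and $\beta_2/B$. Regard
\[
\frac{|m|}{kB}\,\chi\Big(\frac{|m|}{kB^{1-\eta}}\Big)\Omega\Big(\frac{\alpha(y)}A\Big)\phi_0\Big(\frac yY\Big),
\]
times the cutoffs, as a function of $(y/Y,\beta_1/B,\beta_2/B)\in\RR^7$. It has bounded support. Its derivatives of order at most $10$ are $\ll B^{O(\eta)}$, since $YB^2/(qA)\le2B^{3\eta}$. Its Fourier transform is thus $\ll B^{O(\eta)}(1+|\zeta|)^{-10}$, uniformly in $w,q,k$.

For $\zeta\in\RR^7$ let $\phi(y)=\phi_0(y/Y)e(\zeta_1y/Y)$. Define $\psi$ modulo $Q=kq$ by $\psi(kD)=\Delta_D(\phi)$, and $\psi=0$ off the multiples of $k$. This function does not depend on $w$. Let $\cL_{k,\zeta}$ be the quantity $\cL_k$ of Section 3 for this $\psi$, with $R=B^{3/4+3\eta}$. Note that $Q\le R^2$ and $2R<q$.

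We may assume that the plane contains an integer point $\beta(w)$ of length at most $B$, with coordinates $(z(w),q)$. By \eqref{basis}, all such points have their first two coordinates in the square $\square_w=z(w)+[-R/2,R/2]^2$. By Fourier inversion, for every integer point $z_0\in\square_w$,
\begin{equation}\label{Tbound}
T(w,q,k)\ll B^{O(\eta)}\int_{\RR^7}\cL_{k,\zeta}(z_0)\,(1+|\zeta|)^{-10}\,d\zeta.
\end{equation}

\emph{Step 3: the squares hardly overlap.} Fix $q$, and suppose that $\square_w$ and $\square_{w'}$ meet modulo $q$. Then $z(w')=z(w)+q(j_1,j_2)+O(R)$ with $j_1,j_2\in\ZZ$. Let $e_i'$ be the basis attached to $w'$, and define $\gamma\in SL_3(\ZZ)$ by
\[
\gamma e_1=e_1',\qquad\gamma e_2=e_2',\qquad\gamma e_3=e_3'+j_1e_1'+j_2e_2'.
\]
Then $\gamma\beta(w)=\beta(w')+O(R|e_1'|+R|e_2'|)$. The vectors $e_1/W^{1/2}$, $e_2/W^{1/2}$, $\beta(w)/B$ and their images under $\gamma$ all have length $\ll B^{O(\eta)}$. Their determinant is $q/(WB)\ge B^{-2\eta}$. By Cramer's rule the entries of $\gamma$ are $\ll B^{O(\eta)}$. Since $w'=\gamma e_1\times\gamma e_2$, there are $\ll B^{O(\eta)}$ possibilities for $w'$ once $w$ is given.

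We average \eqref{Tbound} over $z_0\in\square_w$ and sum over $w$. As $Q^2/R^2=B^{3/2+O(\eta)}$, this gives
\begin{equation}\label{sumw}
\sum_w|T(w,q,k)|\ll B^{3/2+O(\eta)}\int_{\RR^7}\EE\cL_{k,\zeta}\,(1+|\zeta|)^{-10}\,d\zeta.
\end{equation}

\emph{Step 4: the norms of $\psi$.} Let $G=(a,q)$. For each $y$ the congruence $yD\equiv a$ has at most $G$ solutions $D$ modulo $q$, and likewise with $y$ and $D$ exchanged. Since $1\le Y\le q$, we get
\[
\|\psi\|_\infty\ll G,\qquad\|\psi\|_1\ll GY,\qquad\|\psi\|_2\ll GY^{1/2}.
\]
We have $\psi(kD)=0$ unless $l=(D,q)$ divides $G$. In that case write $D=lD_1$ and $q=lq_1$. By Poisson summation,
\[
\psi(kD)=\frac1{q_1}\sum_{h\ne0}\hat\phi\Big(\frac h{q_1}\Big)e\Big(\frac{h(a/l)\overline{D_1}}{q_1}\Big),
\]
where the bar denotes the inverse modulo $q_1$. Hence
\[
\hat\psi(\mu)=\sum_{l\mid G}\frac1{q_1}\sum_{h\ne0}\hat\phi\Big(\frac h{q_1}\Big)\mathrm{Kl}(-\mu,ha/l;q_1),
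\]
where $\mathrm{Kl}$ is the Kloosterman sum. Weil's bound \cite[Corollary 11.12]{ik} states that $|\mathrm{Kl}(b,b';c)|\le\tau(c)(b,b',c)^{1/2}c^{1/2}$. Also $\hat\phi(x)\ll(1+|\zeta|)^2Y(1+Y|x|)^{-2}$, and $\sum_{h\ne0}(h,q_1)(1+Y|h|/q_1)^{-2}\prec q_1/Y$. Therefore
\[
\|\hat\psi\|_\infty\prec(1+|\zeta|)^2G^{1/2}q^{1/2}.
\]

Corollary \ref{detk} now gives
\[
\EE\cL_{k,\zeta}\ll(1+|\zeta|)^2\,G\,YB^{3/2+O(\eta)}\Big(E\Big(\frac RY\Big)^{1/2}+\frac{ER}Y+\frac1E\Big).
\]
The hypothesis $A\ge B^{5/4+\epsilon}$ implies $R/Y\le B^{-\epsilon+O(\eta)}$. We take $E=B^{\epsilon/4}$, insert the result into \eqref{sumw}, and use $\sum_{q\le WB}(a,q)\prec WB$. The sum \eqref{left} is then
\[
\ll YB^{9/2-\epsilon/4+O(\eta)}=AB^{4-\epsilon/4+O(\eta)}.
\]
For $\eta$ small this proves the proposition, and with it Theorem \ref{bilinear}.
\end{proof}

\section{Sifting for Primes}

We return to the notation of Section 2. For a function $G$ on the positive integers, possibly depending on $X$, put
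\[
\langle G\rangle=\frac{\log Z}{\fS I}\sum_{\nu\in\cP}F(\nu/X)\,G(f(\nu)),\qquad\langle G\rangle_0=\frac{\log Z}Z\sum_{Z<n\le2Z}G(n).
\]
Call $G$ \emph{regular} if $\langle G\rangle-\langle G\rangle_0\to0$ as $X\to\infty$. For primes $p_i$ we write $p_i=Z^{u_i}$. A polytope may contain or omit any of its faces.

\begin{prop}\label{typeII}
Let $\cR$ be a polytope with compact closure in $(0,\infty)^k$ and no facet in the hyperplane $\sum u_i=1$. Suppose that some fixed subsum of the $u_i$ lies in $(1/3,4/9)$ throughout the closure of $\cR$, or in $(5/9,2/3)$ throughout. Then the number of ways to write $n=p_1\cdots p_k$ with $(u_1,\dots,u_k)\in\cR$ is a regular function of $n$.
\end{prop}

\begin{proof}
Only points with $\sum u_i=1+o(1)$ occur. Passing to the complementary subsum and reordering, we may suppose that $u_1+\dots+u_j\in(1/3,4/9)$ with $j<k$. By approximation from above and below, it suffices to treat a smooth weight $\prod\phi_i(u_i)$ in place of $\cR$. Here $\phi_i\ge0$ has compact support in $(0,\infty)$, and $u_1+\dots+u_j\in[1/3+\epsilon,4/9-\epsilon]$ on the support, for some $\epsilon>0$. By the prime number theorem, $\langle G\rangle_0$ tends to
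\begin{equation}\label{limit}
\int\prod_{i=1}^k\frac{\phi_i(u_i)}{u_i}\,du_2\cdots du_k,\qquad u_1=1-u_2-\dots-u_k.
\end{equation}

Let $\fp_i$ denote prime ideals of degree one, of norm $Z^{u_i}$. Put
\[
b(\fb)=\sum_{\fp_1\cdots\fp_j=\fb}\ \prod_{i\le j}\phi_i(u_i),\qquad c(\fa)=\sum_{\fp_{j+1}\cdots\fp_k=\fa}\ \prod_{i>j}\phi_i(u_i).
\]
By Proposition \ref{typeI}(b), the sum over $\nu$ in $\langle G\rangle$ is, with negligible error,
\[
\Sigma(b)=\sum_{\nu\in\cP}F(\nu/X)\sum_{\fa\fb=\nu\fc^{-1}}c(\fa)b(\fb).
\]
For each $\nu$ there are $O(1)$ ideals $\fa$ here with $c(\fa)\ne0$. We compare $b$ with a model. Writing $\fm=\fp_2\cdots\fp_j$, define
\[
H(t)=\sum_{\fp_2,\dots,\fp_j}\frac{\phi_1(u_1)\cdots\phi_j(u_j)}{\Nm\fm\cdot u_1\log Z},\qquad\text{where } Z^{u_1}=\frac t{\Nm\fm}.
\]
Then $H(t)\ll1/\log Z$ and $tH'(t)\ll1/\log^2Z$. With $z_1=\exp\sqrt{\log Z}$, let
\[
b^\sharp(\fb)=\frac{H(\Nm\fb)}{\rho_KV_K(z_1)}\ \text{ if $\fb$ is $z_1$-rough},\qquad b^\sharp(\fb)=0\ \text{ otherwise}.
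\]
Both $b$ and $b^\sharp$ are bounded, and are supported on $z_1$-rough ideals with $Z^{1/3+\epsilon}\le\Nm\fb\le Z^{4/9-\epsilon}$.

In $\Sigma(b^\sharp)$ we have $\Nm\fa\le Z^{2/3-\epsilon/2}$ and $H(\Nm\fb)=H(Z/\Nm\fa)+O(1/\log^2Z)$. Proposition \ref{typeI}(a) with $s\asymp\sqrt{\log Z}$, together with \eqref{mertens}, gives
\[
\Sigma(b^\sharp)=\fS I\sum_\fa\frac{c(\fa)}{\Nm\fa}H\Big(\frac Z{\Nm\fa}\Big)+o\Big(\frac{X^2}{\log Z}\Big).
\]
By the prime ideal theorem, $\log Z$ times the sum over $\fa$ tends to \eqref{limit}. So it remains to prove that $\Sigma(b-b^\sharp)\ll X^2/\log^2X$.

Choose a smooth $\Xi$ with compact support in $K_\RR^\times$ such that $\sum_{B}\sum_{u\in O_K^\times}\Xi(u\beta/B)=1$ on $K_\RR^\times$, where $B$ runs over $2^\ZZ$. This is possible by Dirichlet's unit theorem. Let $\fr$ run over representatives of the ideal classes. We write $\fb=\beta\fr^{-1}$ and $\nu=\alpha\beta$, with $\beta\in\fr$ and $\alpha\in\fc\fr^{-1}$, and insert $\Xi(\beta/B)$. Only the scales $X^{1/3+\epsilon}\ll B\ll X^{4/9-\epsilon}$ occur, and each $\nu$ arises $O(1)$ times.

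Identify $\fr$ with $\ZZ^3$. If $\beta$ is not primitive, then $\nu\in p\fc$ for a prime $p\ge z_1$ dividing $a$. By Lemma \ref{index} there are $\ll X^2/z_1$ such $\nu$, and we discard these terms. Next, cut the range of $\beta$ into cubes of side $B/\log^2X$. In the weight $F(\alpha\beta/X)\Xi(\beta/B)$ replace $\beta$ by the center of its cube. This costs $O(X^2/\log^2X)$ in total.

The condition $\alpha\beta\in\cP$ is equivalent to $\ell(\alpha\beta)=a$ together with $\alpha\beta\in\cP+M_0\fc$. Once $\beta$ is fixed modulo $M_0$, the latter involves only $\alpha$. Identify $\alpha$ with the linear form $\beta\mapsto\ell(\alpha\beta)$, an integer vector of length $\ll X/B$. We have arrived at $(\log X)^{O(1)}$ sums
\begin{equation}\label{pieces}
\sum_{|\alpha|\ll X/B}c'(\alpha)\sum_{\alpha\cdot\beta=a}d(\beta).
\end{equation}
Here $c'$ is bounded, and $d(\beta)$ is $(b-b^\sharp)(\beta\fr^{-1})$ restricted to the primitive vectors in one cube and one class modulo $M_0$.

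We verify \eqref{sw} for every $C'$. Dropping the condition that $\beta$ be primitive changes the sum by $O(B^3/z_1^2)$. So let $\cQ$ be a box inside the cube, and let $\beta_0+r\fr$ be a class with $M_0\mid r$ and $r\le(\log X)^{O(1)}$. If $\beta_0\fr^{-1}$ is not prime to $r$, both $b$ and $b^\sharp$ vanish on this class. Otherwise we claim that their sums are both
\begin{equation}\label{both}
\frac1{\rho_K\varphi_K(r)\covol\fr}\int_\cQ H\Big(\frac{|\Nm\beta|}{\Nm\fr}\Big)d\beta+O_{C}\big(B^3(\log X)^{-C}\big)
\end{equation}
for every $C$. After cutting $\cQ$ into boxes smaller by a large power of $\log X$, we may treat the smooth weights as constants. For $b^\sharp$, apply the fundamental lemma to the primes $p<z_1$ not dividing $r$. The proportion of the class that survives is $r^3V_K(z_1)/\varphi_K(r)$, which gives \eqref{both}. For $b$, fix $\fp_2,\dots,\fp_j$ and write $\fm\fr=\gamma\fr'$, where $\fr'$ is one of our representatives and all conjugates of $\gamma$ have size $\asymp(\Nm\fm)^{1/3}$. Then $\beta/\gamma$ runs over a convex set and over one invertible class modulo $r\fr'$. Apply Proposition \ref{mitsui} with $T\asymp B(\Nm\fm)^{-1/3}$. This exceeds a fixed power of $X$ on the support of $\phi_1$, and primes of higher degree are negligible. Summing over $\fm$, with $\sum1/\Nm\fm\ll1$, gives \eqref{both} again.

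After adjusting $B$ and $d$ by constant factors, Theorem \ref{bilinear} applies with $A\asymp X/B$. By Cauchy's inequality each sum \eqref{pieces} is $\ll A^2B^2(\log X)^{-C}\ll X^2(\log X)^{-C}$ for every $C$. This completes the proof.
\end{proof}

We now follow Harman's method \cite{harman}. Let $\varrho(n,z)$ be $1$ if $n$ is a $z$-rough integer, and $0$ otherwise. Buchstab's identity states that for $z'\le z$,
\[
\varrho(n,z)=\varrho(n,z')-\sum_{z'\le p<z}\varrho(n/p,p).
\]
Fix $0<\epsilon<1/100$ and put
\[
\mathcal J=[\tfrac13+\epsilon,\tfrac49-\epsilon]\cup[\tfrac59+\epsilon,\tfrac23-\epsilon],\qquad z=Z^{1/9-2\epsilon}.
\]
Consider a sum $\sum\varrho(n/p_1\cdots p_j,p_j)$ over a polytope on which the $u_i$ are bounded away from $0$, their sum is bounded away from $1$, and a fixed subsum lies in $\mathcal J$. We call it a \emph{bilinear term}. Factoring $n/p_1\cdots p_j$ into its boundedly many prime factors, we see from Proposition \ref{typeII} that bilinear terms are regular.

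\begin{lemma}\label{harman}
Let $j\ge0$. The sum of $\varrho(n/p_1\cdots p_j,z)$ over the primes $p_1>\dots>p_j\ge z$ in a polytope on which $u_1+\dots+u_j\le5/9$ is regular.
\end{lemma}

\begin{proof}
Let $\delta$ be small. Apply Buchstab's identity repeatedly with $z'=Z^\delta$. This introduces primes $z>p_{j+1}>p_{j+2}>\dots\ge Z^\delta$. We stop decomposing a term $\varrho(n/p_1\cdots p_i,p_i)$ as soon as $p_1\cdots p_i>Z^{5/9+\epsilon}$. At that point $p_1\cdots p_i\le Z^{5/9+\epsilon}z=Z^{2/3-\epsilon}$, so the stopped terms are bilinear.

What remains is $G(n)=\sum\pm\varrho(n/m,Z^\delta)$, over distinct integers $m=p_1\cdots p_i\le Z^{5/9+\epsilon}$ that range over finitely many polytopes. Apply Proposition \ref{typeI} with $1/10$ in place of $\epsilon$ and $s=1/(100\delta)$. Using \eqref{mertens} we get
\[
\langle G\rangle=\log Z\prod_{p<Z^\delta}\Big(1-\frac1p\Big)\sum\pm\frac{\rho(p_1)\cdots\rho(p_i)}{p_1\cdots p_i}+O(\delta^{-2}e^{-s})+o(1).
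\]
The fundamental lemma gives the same formula for $\langle G\rangle_0$, with $\rho$ replaced by $1$. By the prime ideal theorem the two main terms have the same limit. Now let $\delta\to0$.
\end{proof}

\begin{thm}\label{general}
Under the assumptions of Section 2, for all sufficiently large $X$ and uniformly in $\xi$,
\[
0.34\,\frac{\fS I}{3\log X}\le\sum_{\substack{\nu\in\cP\\ f(\nu)\text{ prime}}}F(\nu/X)\ll\frac{X^2}{\log X}.
\]
\end{thm}

\begin{proof}
The upper bound follows from Proposition \ref{typeI}(a), taking $\fa=(1)$ and sifting up to a small power of $Z$. For $n\asymp Z$, the indicator function of the primes is
\[
\varrho(n,z)-\sum_{z\le p_1<Z^{1/2+\epsilon}}\varrho(n/p_1,z)+\sum_{z\le p_2<p_1<Z^{1/2+\epsilon}}\varrho(n/p_1p_2,p_2).
\]
The first two terms are regular by Lemma \ref{harman}. In the part of the double sum with $u_1+u_2<1/3$, replace the summand by
\[
\varrho\Big(\frac n{p_1p_2},z\Big)-\sum_{z\le p_3<p_2}\varrho\Big(\frac n{p_1p_2p_3},z\Big)+\sum_{z\le p_4<p_3<p_2}\varrho\Big(\frac n{p_1p_2p_3p_4},p_4\Big).
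\]
The first two of the resulting sums are regular, since $u_1+u_2+u_3<1/2$. The quadruple sum and the rest of the double sum have nonnegative terms. We keep their bilinear parts, as specified below, and call the remainder $G^*\ge0$. Then
\[
\langle1_{\mathrm{prime}}\rangle\ge1-\langle G^*\rangle_0+o(1).
\]
In computing $\langle G^*\rangle_0$ we may put $\epsilon=0$ in the boundaries of all regions, at a cost of $O(\epsilon)+o(1)$.

In the quadruple sum $u_2+u_3+u_4\ge1/3$. If this subsum exceeds $4/9$, then
\[
\frac59<\frac43\cdot\frac49<u_1+u_2+u_3+u_4\le2(u_1+u_2)<\frac23.
\]
We keep the terms in which one of these two subsums lies in $\mathcal J$, and lose only $O(\epsilon)$.

In the rest of the double sum we keep the terms with $u_1\in\mathcal J$ or $u_1+u_2\in\mathcal J$. The loss is
\[
\iint\omega\Big(\frac{1-u_1-u_2}{u_2}\Big)\frac{du_1\,du_2}{u_1u_2^2},
\]
taken over the two regions
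\begin{align*}
\cR_1&:\quad\tfrac29<u_1<\tfrac13,\quad\tfrac49-u_1<u_2<\min(u_1,\tfrac59-u_1),\\
\cR_2&:\quad\tfrac49<u_1<\tfrac12,\quad\tfrac23-u_1<u_2<\tfrac12(1-u_1).
\end{align*}
Here $\omega$ is Buchstab's function, which vanishes for $t<1$, equals $1/t$ for $1\le t\le2$, and is less than $0.57$ for $t\ge2$. On $\cR_1$ its argument is at least $8/5$, so $\omega\le5/8$. The integral over $\cR_1$ is thus at most
\[
\frac58\iint_{\cR_1}\frac{du_1\,du_2}{u_1u_2^2}=\frac58\Big(\frac94\log3-\frac9{10}-\frac95\log\frac32\Big)<0.527.
\]
On $\cR_2$ the argument lies in $[1,2]$, and the integral is
\[
\int_{4/9}^{1/2}\log\Big(\frac1{2-3u}\Big)\frac{du}{u(1-u)}\le\frac{81}{20}\cdot\frac1{18}\cdot\frac{\log(3/2)+\log2}2<0.124,
\]
because $-\log(2-3u)$ is convex. Hence $\langle1_{\mathrm{prime}}\rangle\ge0.349-O(\epsilon)-o(1)$, and we take $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
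Take $\fc=O_K$, let $\Lambda$ be the group of integers of trace zero, and let $\cP$ be the coset of trace $a$, with $X=a$. Admissibility says that $g(p)<1$ for all $p$. Choose $0\le F\le1$, supported in the totally positive cone and equal to $1$ on $99\%$ of the triangle of totally positive points of trace one. Then $I\ge0.99\,r_a$, and Theorem \ref{general} gives the lower bound. The proof of Proposition \ref{typeI}(a) does not use that the support of $F$ lies in $K_\RR^\times$. Applying it to a smooth majorant of the closed triangle gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
As $f$ is irreducible, its three linear factors are conjugate. So $f$ is a rational multiple of $\Nm(\xi+\xi_1x+\xi_2y)$, with $\xi,\xi_1,\xi_2$ in a cubic field. These are linearly independent over $\QQ$, because the lines have no common point. Let $\fc$ be the fractional ideal they generate, and let $\Lambda=\ZZ\xi_1+\ZZ\xi_2$. By Gauss's lemma the norm polynomial has content $\Nm\fc$, while $f$ has content $1$. Changing signs if necessary, we have $f=\Nm(\xi+\xi_1x+\xi_2y)/\Nm\fc$. Apply Theorem \ref{general} with $F$ supported near a point $x_0\xi_1+y_0\xi_2$ of positive norm, where $|x_0|,|y_0|<1$, and positive at that point. The upper bound follows as in the previous proof.
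\end{proof}

\begin{rmk}
We do not obtain the asymptotic formula for $P_a$. The loss in Theorem \ref{general} comes from factors of norm between $Z^{4/9}$ and $Z^{5/9}$, which Theorem \ref{bilinear} would reach if it held down to $A=B^{1+\epsilon}$. The threshold for $a$ is ineffective, since Proposition \ref{mitsui} relies on Siegel's theorem.
\end{rmk}

\section{Two Examples}

Let $K=\QQ(\theta)$ with $\theta^3+2\theta^2-3\theta-1=0$. This is the field of discriminant $257$ used in the computations of \cite{mao}. Since $\Tr(1+\theta)=1$, admissibility at $p$ depends only on $a$ modulo $p$. The units $\theta$ and $\theta^{-1}$ have traces $-2$ and $-3$. So if $p\nmid a$, a rational multiple of one of them has trace $a$ modulo $p$ and norm prime to $p$. If $p\mid a$, we use $2+3\theta$ or $5\theta+\theta^2$, which have trace zero and norms $-43$ and $61$. Thus every positive integer is admissible, and \emph{every sufficiently large integer is the trace of a totally positive prime of $K$}.

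For the second example, fix an integer $t\ne0$ and consider
\[
\Nm\big(x+y\sqrt[3]2+t\sqrt[3]4\big)=x^3+2y^3-6txy+4t^3.
\]
The values at $(0,0)$ and $(1,0)$ are consecutive integers, so there is no fixed prime divisor. By Theorem \ref{poly}, this polynomial in $x$ and $y$ represents infinitely many primes for each $t\neq0$. The remaining value $t=0$ is the theorem of Heath-Brown.

\begin{thebibliography}{99}

\bibitem{af} A. Ash and S. Friedberg, Hecke $L$-functions and the distribution of totally positive integers, \emph{Canad. J. Math.} 59 (2007), 673--695.

\bibitem{behnke} H. Behnke, \"Uber analytische Funktionen und algebraische Zahlen, \emph{Abh. Math. Sem. Univ. Hamburg} 2 (1923), 81--111.

\bibitem{dfi} W. Duke, J. Friedlander and H. Iwaniec, Bilinear forms with Kloosterman fractions, \emph{Invent. Math.} 128 (1997), 23--43.

\bibitem{fi} J. Friedlander and H. Iwaniec, The polynomial $X^2+Y^4$ captures its primes, \emph{Ann. of Math.} 148 (1998), 945--1040.

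\bibitem{opera} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.

\bibitem{gmpp} L. Grimmelt, J. Merikoski, M. Pandey and A. Pascadi, Primes and the M\"obius function over quadratic polynomials, arXiv:2610.41356.

\bibitem{harman} G. Harman, \emph{Prime-Detecting Sieves}, Princeton Univ. Press, 2007.

\bibitem{hb} D. R. Heath-Brown, Primes represented by $x^3+2y^3$, \emph{Acta Math.} 186 (2001), 1--84.

\bibitem{hbm1} D. R. Heath-Brown and B. Z. Moroz, Primes represented by binary cubic forms, \emph{Proc. London Math. Soc.} 84 (2002), 257--288.

\bibitem{hbm2} D. R. Heath-Brown and B. Z. Moroz, On the representation of primes by cubic polynomials in two variables, \emph{Proc. London Math. Soc.} 88 (2004), 289--312.

\bibitem{hecke} E. Hecke, \"Uber analytische Funktionen und die Verteilung von Zahlen mod.\ eins, \emph{Abh. Math. Sem. Univ. Hamburg} 1 (1922), 54--76.

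\bibitem{huxley} M. N. Huxley, The large sieve inequality for algebraic number fields, \emph{Mathematika} 15 (1968), 178--187.

\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{kai} W. Kai, Notes on Mitsui's Prime Number Theorem with Siegel zeros, arXiv:2209.11816.

\bibitem{li} X. Li, Prime values of a sparse polynomial sequence, arXiv:2111.05403.

\bibitem{mao} T. Mao, The distribution of integers in a totally real cubic field, arXiv:1606.04049.

\bibitem{maynard} J. Maynard, Primes represented by incomplete norm forms, \emph{Forum Math. Pi} 8 (2020), e3.

\bibitem{mer} J. Merikoski, The polynomials $X^2+(Y^2+1)^2$ and $X^2+(Y^3+Z^3)^2$ also capture their primes, \emph{Proc. London Math. Soc.} 127 (2023).

\bibitem{mitsui} T. Mitsui, Generalized prime number theorem, \emph{Jap. J. Math.} 26 (1956), 1--42.

\bibitem{pascadi} A. Pascadi, Sums of Kloosterman fractions and applications, arXiv:2611.34917.

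\end{thebibliography}

\end{document}
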